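\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}
\def\bT{\mathsf{T}}\def\sH{\mathsf{H}}\def\sJ{\mathsf{J}}\def\sY{\mathsf{Y}}\def\sW{\mathsf{W}}
\def\cF{\mathcal{F}}\def\cH{\mathcal{H}}\def\cM{\mathcal{M}}\def\cZ{\mathcal{Z}}
\def\g{\mathfrak{g}}\def\e{\epsilon}\def\git{/\!\!/}
\def\Hilb{\mathrm{Hilb}^n(\C^2)}

\begin{document}
\title{Hodge theory of the quantum differential equation for $\Hilb$ and Nakajima varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the quantum differential equation of a Nakajima quiver variety at real values $\e$ of the equivariant parameters. Away from explicit hyperplanes, we prove that it underlies a variation of Hodge structure on the whole K\"ahler moduli space, polarized by a Hermitian form built from the Gamma class. The Hodge numbers are the Betti numbers of the fixed locus of $\exp(2\pi i\e)$, shifted by ages. For small positive $\e$ the Hodge filtration is the filtration by cohomological degree. Thus equivariant quantum cohomology satisfies the Hodge--Riemann relations at every nonsingular value of the K\"ahler parameters. For $\Hilb$ we find the sharp range of parameters and a product formula for the Hodge numbers. The cases $n=2,3$ are worked out in the Appendix.
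\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Quantum differential equation}

The quantum differential equation (qde) of $\Hilb$, found by A.~Okounkov and R.~Pandharipande \cite{OP}, is a Fuchsian system on $\mathbb{P}^1$ depending on two equivariant parameters $\e_1,\e_2$. A.~Smirnov \cite{S1} expressed its monodromy through the wall-crossing operators of the quantum toroidal algebra. One may still ask what global property distinguishes this equation among Fuchsian systems with the same exponents.

For $n=2$ there is a classical geometric interpretation. The qde is hypergeometric, and for $0<\e_1,\e_2<1/2$ the ratio of two solutions maps the upper half-plane onto a hyperbolic triangle. We prove the corresponding statement for all $n$, and for all Nakajima varieties $X$. The hyperbolic plane is replaced by a period domain.

\subsection{Hermitian form}

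Let $\Psi(z)z^{\lambda}$ be the fundamental solution at $z=0$. For real $\e$, consider the following form on solutions $\psi_a=\Psi(z)z^\lambda a$:
\begin{equation}\label{form}
(\psi_a,\psi_b)=\int_X a\,\bar b\;\frac{\Gamma(1+TX)}{\Gamma(1-TX)} .
\end{equation}
We call it the {\it Gamma form}. It is usually indefinite. We prove (Theorem \ref{main}) that it is invariant under the monodromy and polarizes a variation of Hodge structure. The variation is defined wherever the qde is nonsingular, not only near $z=0$.

\subsection{Hodge numbers}

Put $t=\exp(2\pi i\e)$ and assume that the fixed locus $X^t$ is compact. If $t$ acts on $TX$ along a component $F\subset X^t$ with eigenvalues $e^{2\pi i w}$, set
$$
\iota(F)=\sum_w\{w\}-\tfrac12\hbar\dim X\ \in\Z .
$$
Here $\{w\}$ is the fractional part and $\hbar$ is the weight of the symplectic form. The Hodge numbers $h_p$ of the qde are given by
\begin{equation}\label{hodge}
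\sum_p h_p\,y^p=\sum_{F\subset X^t}y^{\iota(F)}\sum_j b_{2j}(F)\,y^j .
\end{equation}
For $\Hilb$ this becomes a product formula (Theorem \ref{hilb}). It is governed by the fractions with denominator at most $n$, which also label the wall-crossing operators of \cite{S1}.

\subsection{Hodge--Riemann relations in quantum cohomology}

For small positive $\e$ the Hodge filtration is constant in $z$: it is the filtration of $H^\bullet_\bT(X)$ by degree (Theorem \ref{HR}). Hence, for every nonsingular $z$,
\begin{equation}\label{hr}
(-1)^p\,(a,a)_z>0
\end{equation}
for each nonzero class $a$ of degree $\le 2p$ which is orthogonal to all classes of smaller degree. The case $p=0$ says that $(1,1)_z$, known in physics as the two-sphere partition function, is positive.

\subsection{Outline of the proof}

We add an adjoint field to the quiver and pass to the maximal torus of the gauge group. The result is a resonant hypergeometric system. In Section \ref{abelian} we determine the Hodge filtration and the polarization of its pure part. In Section \ref{anti} we compare the qde with the Weyl anti-invariants of the pure part. The main difficulty is that the abelian system knows nothing about the moment map equation, and so has too many solutions. A vanishing cycle argument shows that the extra solutions do not survive in the pure anti-invariant part. The same argument produces the ages in (\ref{hodge}).

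\subsection{Connections with earlier work}

The expectation that quantum cohomology carries a polarized Hodge structure goes back to Cecotti--Vafa \cite{CV} and Morrison \cite{Mo}. Iritani \cite{I} proved positivity near the large volume point for the non-equivariant theory of projective targets. The sphere partition function was computed in \cite{BC,DGLL}, proposed as a K\"ahler potential in \cite{J}, and studied for instanton moduli spaces in \cite{BSTV}. For $\Hilb$, the form (\ref{form}) is essentially the Macdonald inner product which appears in \cite{OP}.

Hodge numbers of the one-variable hypergeometric equations, which include the qde of $T^*\mathbb{P}^n$, were conjectured by Corti--Golyshev and computed by Fedorov \cite{CG,F}. For the Hodge theory of the KZ equations see \cite{BF} and the references there. Etingof and Varchenko \cite{EV} study the equations considered here as periodic pencils of connections.

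We use several known tools: the Hodge theory of hypersurfaces in tori \cite{B,St}, cohomology-valued Gamma series \cite{St,BH}, hypergeometric difference modules \cite{LS}, abelianization \cite{Ma,BCK,We}, and the standard description of $X$ as a critical locus. For generic parameters, the invariant form of the abelian system is the one conjectured by Beukers \cite{Be} and constructed by Goto and Matsubara-Heo \cite{GM}.

\section{Quantum differential equation of a Nakajima variety}

\subsection{Quiver varieties}

Fix a quiver with vertex set $I$ and dimension vectors $\mathsf v,\mathsf w$. Let $G=\prod GL(\mathsf v_i)$, let $M$ be the space of representations of the doubled framed quiver, and let $\mu:M\to\g^*$ be the moment map. We assume that
$$X=\mu^{-1}(0)\git_\theta G$$
is nonempty, and choose $\theta$ in its chamber so that $\theta\cdot \mathsf v'\ne0$ for $0<\mathsf v'\le \mathsf v$. Let $\bT$ be the standard torus rescaling the edges, the framings and the symplectic form. It contains the dilations of $M$. The weight of $\mu$ is $\hbar$.

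All equivariant parameters are evaluated at a point $\e\in\mathrm{cochar}(\bT)\otimes\R$. We call $\e$ {\it generic} if no nonzero character of $\bT$ is an integer on $\e$. In this case $X^t=X^\bT$ is compact and $\int_X$ is defined by localization. For a bundle $E$ with Chern roots $w$ we write $\Gamma(1\pm E)=\prod\Gamma(1\pm w)$.

The ring $H^\bullet_\bT(X)$ is free over $H_\bT^\bullet(pt)$ and is generated by tautological classes \cite{MN}. Let $H_\e$ be its specialization at $\e$, and let $H_\e^{\le p}$ be the image of $H^{\le 2p}_\bT(X)$. The graded pieces of this filtration have dimensions $b_{2p}(X)$.

\subsection{Vertex functions}

Let $z$ be the coordinate on the K\"ahler torus $\mathsf K=(\C^\times)^I$. Let $\lambda_i$ be the first Chern classes of the tautological bundles and put $z^\lambda=\prod z_i^{\lambda_i}$. For a symmetric polynomial $\tau$ in their Chern roots, quasimap theory defines the vertex function $V^\tau(z)$ and the capped vertex $\hat\tau(z)$. We refer to \cite[Sections 7, 8]{O}, and to \cite{DKK} for the cohomological version. The weight rotating the source curve is set to $-1$. We use three facts.

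\begin{itemize}
\item $\hat\tau=\Psi V^\tau$, where $\Psi=1+O(z)$ is the capping operator. The matrix $\Psi z^\lambda$ is a fundamental solution of the qde $\nabla\psi=0$, where $\nabla_i=z_i\partial_{z_i}-\mathbf m_i(z)$. Equivalently,
\begin{equation}\label{div}\nabla_i\hat\tau=-\widehat{\lambda_i\tau}.\end{equation}
\item $\hat\tau=\tau+O(z)$ is a non-localized class of the same degree as $\tau$.
\item $\hat\tau$ is rational in $z$. In K-theory this is proved in \cite{S2,Zhu}; see also \cite[Theorem 2.9]{KPSZ}. The cohomological statement follows by clearing denominators and taking the lowest term of the Chern character.
\end{itemize}

It follows that the $\hat\tau$ with $\deg\tau\le p$ span $H_\e^{\le p}$ for general $z$. It also follows that $\mathbf m_i(z)$ is rational in $z$ and polynomial in $\e$. Let $U\subset\mathsf K$ be the complement of its poles.

``Near $z=0$'' always means $z=s^\theta z_0$, with $z_0$ in a compact set and $s>0$ small. For generic $\e$, formula (\ref{form}) defines a flat Hermitian form $(\ ,\ )_z$ on $H_\e$ near $z=0$.

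\subsection{Admissible parameters}\label{graph}

Let $T\subset G$ be the diagonal torus and $\Lambda\cong\Z^r$ its cocharacter lattice. Write $\sigma=(\sigma_1,\dots,\sigma_r)\in\Lambda\otimes\C$. Consider the list of affine functions
$$w_i(\sigma)=\rho_i(\sigma)+\beta_i,\qquad i=1,\dots,m,$$
consisting of the $T\times\bT$-weights of $M$ and of the functions $1-\hbar-\alpha(\sigma)$. Here $\alpha$ runs over the weights of $\g$, zero weights included.

Put $\sigma_0=0$. Each $\rho_i$ has the form $\sigma_a-\sigma_b$, so the indices $i$ are the arrows of an oriented graph on $\{0,\dots,r\}$. A {\it cycle} is a simple oriented cycle of this graph, possibly a loop.

\begin{Definition}
{\it We call $\e$ admissible if the sum of the $\beta_i$ over a cycle never lies in $\Z_{\le0}$. We call $\e$ positive if all these sums are positive.}
\end{Definition}

Generic $\e$ are admissible. Indeed, a cycle of $\bT$-weight zero contains arrows coming from $\g$, and its sum is the number of such arrows. So only a locally finite union of hyperplanes is excluded. If all $\bT$-weights of $M$ are positive and $\hbar<1$, then $\e$ is positive.

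\subsection{Variations of Hodge structure}

A {\it polarized variation of Hodge structure} is a flat complex bundle with a flat Hermitian form and an increasing filtration by holomorphic subbundles $\cF_p$. We require that $\nabla\cF_p\subset\cF_{p+1}\otimes\Omega^1$, that the form is nondegenerate on each $\cF_p$, and that $\pm(-1)^p(\ ,\ )$ is positive definite on $\cF_p\cap\cF_{p-1}^\perp$, with a sign independent of $p$. We use the following standard facts \cite{G,GS,D}.

\begin{itemize}
\item[(H1)] If $\delta$ is the Gram determinant of a holomorphic frame of $\cF_p$, then $\log|\delta|$ is plurisuperharmonic.
\item[(H2)] If the flat bundle extends across a closed analytic subset, so does the polarized variation.
\item[(H3)] On a quasi-projective base the monodromy is semisimple. The variation is a direct sum of irreducible ones, each unique up to a shift of $p$.
\end{itemize}

\subsection{Main theorems}

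\begin{Theorem}\label{main}
{\it Let $\e$ be admissible.
\begin{itemize}
\item[(a)] The Gamma form extends continuously from generic parameters to $\e$, and is invariant under the monodromy of the qde.
\item[(b)] The quotient of $(H_\e,\nabla)$ by the radical of this form underlies a variation of Hodge structure on $U$, polarized by the Gamma form.
\item[(c)] If $X^t$ is compact, the radical is zero and the numbers $h_p=\mathrm{rk}\,\cF_p/\cF_{p-1}$ are given by (\ref{hodge}).
\end{itemize}}
\end{Theorem}

For noncompact $X^t$ we prove only that (\ref{hodge}) is an upper bound.

\begin{Theorem}\label{HR}
{\it Assume that $\e$ is positive and that all weights of $TX$ on $X^\bT$ lie in $(-1,1)$. Then the Gamma form is nondegenerate, $\cF_p=H_\e^{\le p}$, and (\ref{hr}) holds for all $z\in U$.}
\end{Theorem}

Taking $p=0$ and using (H1) we obtain:

\begin{Corollary}
{\it Under these assumptions $(1,1)_z>0$, and $-\log(1,1)_z$ is plurisubharmonic on $U$.}
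\end{Corollary}

\begin{Remark}\label{gw}
Quasimap wall-crossing identifies $\nabla$ with the Gromov--Witten connection of \cite{MO}, up to a scalar gauge transformation $e^{\hbar f(z)}$. See \cite{CK} for isolated fixed points, which covers $\Hilb$, and \cite{Zhou} for the general wall-crossing formula.

Such a factor does not affect the theorems. For generic $\e$ the determinants of both connections have unitary monodromy, by Theorem \ref{main} and by the formula of \cite{MO}. So $|e^{\hbar f}|$ is single-valued, and the two Gamma forms differ by a positive function. By (H2) the theorems then hold on the regular locus of the Gromov--Witten connection.
\end{Remark}

\section{Abelian hypergeometric system}\label{abelian}

In this section the $\rho_i$ are as in Section \ref{graph}, but $\beta\in\R^m$ is arbitrary. The $\rho_i$ span $\Lambda^*$ and are symmetric under $\rho\mapsto-\rho$, so $\sum\rho_i=0$. Any $r$ independent ones form a basis of $\Lambda^*$. By the choice of $\theta$, it is not in the span of fewer than $r$ of them. The variable $z$ now lies in $T^\vee=\mathrm{Hom}(\Lambda,\C^\times)$.

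\subsection{Gamma products}

Call $k\in\Z^m$ {\it admissible}, {\it nonnegative} or {\it positive} if all sums of $\beta_i+k_i$ over cycles are, respectively, outside $\Z_{\le0}$, nonnegative or positive. Put $|k|=\sum k_i$ and
$$f_k(\sigma)=\prod_i\Gamma(1-w_i(\sigma)-k_i)^{-1}.$$
Then $f_{k+e_i}=-(w_i+k_i)f_k$, and $f_{k+\rho(d)}(\sigma)=f_k(\sigma+d)$ for $d\in\Lambda$. For $x\in\Lambda\otimes\C$ let
$$S_x=\{i:w_i(x)\in\Z\},\qquad A_k(x)=\{i:w_i(x)+k_i\in\Z_{\le0}\}.$$
Near $x$, the function $f_k$ is a unit times $\prod_{i\in S_x\setminus A_k(x)}\rho_i(\sigma-x)$. If $k$ is admissible, then $A_k(x)$ is acyclic, that is, it contains no cycle.

\begin{Lemma}\label{simple}
{\it The span $\mathfrak M$ of the $f_k$ with $k$ admissible has no proper nonzero subspace stable under multiplication by $\C[\sigma]$ and translation by $\Lambda$.}
\end{Lemma}

\begin{proof}
The nonzero $f_k$ are rational multiples of each other. So a nonzero stable subspace $\mathfrak N$ contains a nonzero element $gf_k$, with $g$ a polynomial and $k$ admissible.

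Fix an admissible $k'$ and a point $x$. Since $A_{k'}(x)$ is acyclic, the $d\in\Lambda$ with $A_k(x+d)\supset A_{k'}(x)$ are Zariski dense. Choose one with $g(x+d)\neq0$. Then the rational function $f_{k'}(\sigma)/(gf_k)(\sigma+d)$ is regular at $x$. Thus the ideal of polynomials $g'$ with $g'f_{k'}\in\mathfrak N$ has no zeros, and $f_{k'}\in\mathfrak N$.
\end{proof}

In particular, $\mathfrak M$ is spanned by the positive $f_k$ and is generated by any one admissible $f_k$.

\subsection{Gamma series}

For $x\in\Lambda\otimes\R$ let $Y_x=\C^{S_x}\git_\theta T$. This is a smooth toric variety, projective over an affine cone. It depends only on $x$ modulo $\Lambda$, and it is nonempty for finitely many classes, which we call {\it sectors}.

The cohomology of $Y_x$ is generated by the Chern roots $\xi\in H^2(Y_x)\otimes\Lambda$. Put $D_i=\rho_i(\xi)$. For $A\subset S_x$, the product
\begin{equation}\label{stratum}\prod_{i\in S_x\setminus A}D_i\end{equation}
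is the class of $\C^A\git_\theta T$. This subvariety is empty unless $\theta\in\mathrm{cone}(\rho_i:i\in A)$, and it is compact if $A$ is acyclic. Summing over sectors, define
$$\sH=\bigoplus_x H^\bullet(Y_x),\qquad \sJ=\bigoplus_x\mathrm{Im}\big(H_c^\bullet(Y_x)\to H^\bullet(Y_x)\big).$$
The ideal $\sJ$ is spanned by the classes (\ref{stratum}) with $A$ acyclic. We place $H^{2j}(Y_x)$ in degree $j-\sum_i\lfloor w_i(x)\rfloor$.

Consider the $\sH$-valued series
$$\Phi[f]=\sum_{x\in\Lambda\otimes\R}z^{-x-\xi}f(x+\xi),\qquad \Phi_k=\Phi[f_k].$$
The term of $\Phi_k$ at $x$ is divisible by (\ref{stratum}) with $A=A_k(x)$. Hence $\Phi_k$ takes values in $\sJ$ if $k$ is admissible. For any $k$, the sum is supported on finitely many shifted simplicial cones on which $-\theta$ is proper and bounded below. Since $\sum\rho_i=0$, it converges near $z=0$ by Stirling's formula. The map $\Phi$ turns multiplication by $\sigma$ into $-z\partial_z$, and translation by $d$ into multiplication by $z^d$.

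\subsection{Leading terms}

For nonnegative $k$, the polytope $\{x:w_i(x)+k_i\ge0\text{ for all }i\}$ is nonempty and compact. By the choice of $\theta$, it has a unique point $x_k$ where $\theta$ is minimal. Put
$$\nu_i=\lfloor w_i(x_k)+k_i\rfloor,\qquad D^\nu=\prod D_i^{\nu_i}\in H^\bullet(Y_{x_k}).$$
Let $\mathbf\Gamma\in\sH$ be the unit with components $\prod_i\Gamma(1-\{w_i(x)\}-D_i)$.

\begin{Lemma}\label{lead}
{\it The map $k\mapsto(x_k,\nu)$ is a bijection from nonnegative $k$ modulo $\rho(\Lambda)$ to pairs of a sector $x$ and a vector $\nu\in\Z_{\ge0}^m$ with $\theta\in\mathrm{cone}(\rho_i:i\in S_x,\ \nu_i=0)$. The vector $k$ is positive if and only if $\{i\in S_x:\nu_i=0\}$ is acyclic. The monomial $D^\nu$ has degree $|k|$, and for some $\eta>0$
$$\mathbf\Gamma\, z^{x_k+\xi}\,\Phi_k=\pm D^\nu+(\text{constant terms of lower degree})+O(s^\eta).$$}
\end{Lemma}

\begin{proof}
The set $\{i\in S_x:\nu_i=0\}$ consists of the inequalities which are equalities at $x_k$. The cone condition says exactly that $x_k$ is the minimum, which gives the bijection. The sum over a cycle is $\sum(w_i(x_k)+k_i)$, which gives the criterion for positivity. The degree of $D^\nu$ is $|\nu|-\sum\lfloor w_i(x_k)\rfloor=|k|$.

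If the term at $x$ is nonzero, then $\theta$ is a positive combination of a basis of weights $\rho_i$ with
$$w_i(x)+k_i\le0\le w_i(x_k)+k_i.$$
So $\theta(x)<\theta(x_k)$ unless $x=x_k$. The term at $x_k$ is computed from
$$\Gamma(1-a)/\Gamma(1-a-\nu)=(-1)^\nu a(a+1)\cdots(a+\nu-1).\qedhere$$
\end{proof}

\subsection{Hodge filtration}

We recall the theorem of Batyrev and Stienstra \cite{B,St}; see also \cite[Sections 3, 4]{KM}. Let $R$ be the graded semigroup ring of the cone over a lattice polytope of positive dimension. Let $P=\sum c_i\mathbf y^{a_i}\in R_1$ be a nondegenerate Laurent polynomial with this Newton polytope. For a linear form $\ell$ put $\partial_\ell\mathbf y^b=\ell(b)\mathbf y^b$. Then:
\begin{itemize}
\item the $\partial_\ell P$, for $\ell$ in a basis, form a regular sequence in $R$;
\item $R/\sum_\ell(\partial_\ell+\partial_\ell P)R$ is the middle cohomology of the torus relative to $\{P=0\}$, with Gauss--Manin connection $\partial_{c_i}+\mathbf y^{a_i}$;
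\item the Hodge filtration is the filtration by degree;
\item the interior monomials span the lowest step of the weight filtration, which is a polarizable variation of pure Hodge structure.
\end{itemize}

We take for $a_i$ the image of $e_i$ in $L=\Z^m/\rho(\Lambda)$. Nondegeneracy depends only on the point $z\in T^\vee$ given by $z^d=c^{\rho(d)}$. It holds on a Zariski open set $U^{ab}$. This set contains the region near $z=0$, because $\theta$ defines a vertex of the secondary polytope \cite[Chapter 10]{GKZ}.

Let $\cM$ be the $\mathcal O$-module on $U^{ab}$ with generators $\omega_k$, for nonnegative $k$, and relations
\begin{equation}\label{rel}
\omega_{k+\rho(d)}=z^d\omega_k,\qquad \sum_i\ell_i\big(\omega_{k+e_i}+(\beta_i+k_i)\omega_k\big)=0\ \text{ if }\ \sum_i\ell_i\rho_i=0 .
\end{equation}
Regarding $\rho_i$ as an invariant vector field on $T^\vee$, we define a connection by
\begin{equation}\label{conn}\nabla_{\rho_i}\omega_k=\omega_{k+e_i}+(\beta_i+k_i)\omega_k .\end{equation}
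Let $\cF_h\cM$ be spanned by the $\omega_k$ with $|k|\le h$. Let $\cH\subset\cM$ be spanned by the positive $\omega_k$, with the induced filtration. The series $\Phi_k$ satisfy (\ref{rel}) and (\ref{conn}). So $\omega_k\mapsto\Phi_k$ is a flat map $\Phi:\cM\to\sH$ near $z=0$.

Divide $\R^m$ into {\it cells} by the hyperplanes on which a signed sum of the $\beta_i$ over an unoriented simple cycle is an integer. Rational points are dense in each cell. The sets of nonnegative and positive $k$, and the graded spaces $\sH$ and $\sJ$, are constant on a cell.

\begin{Lemma}\label{filt}
{\it For $\beta$ in a cell, $\cM$ is a filtered vector bundle with a connection depending algebraically on $\beta$. Near $z=0$ the map $\Phi$ identifies the fibers of $\cM$ and $\cH$ with $\sH$ and $\sJ$, and
\begin{equation}\label{limit}\lim_{s\to0}\ \mathbf\Gamma z^\xi\,\Phi(\cF_h\cH)=\sJ_{\le h}.\end{equation}
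For rational $\beta$, $\cH$ is a polarizable variation of Hodge structure whose monodromy is irreducible, unless $\cH=0$.}
\end{Lemma}

\begin{proof}
Let $\beta$ be rational. Adding loops with $0<\beta_i<1$ does not change $\cM$. So we may assume that $\sum\beta_i\in\Z$ and $m-r\ge2$. Apply the quoted theorem to the lattice $L'=L+\Z\sum\beta_ia_i$. The finite group dual to $L'/L$ preserves $P$, and we take the isotypic part spanned by the monomials $\mathbf y^{\sum(\beta_i+k_i)a_i}$.

Such a monomial lies in the cone when $k$ is nonnegative, and in its interior when $k$ is positive. Multiplied by $c^{\beta+k}$, these monomials satisfy exactly (\ref{rel}) and (\ref{conn}). Thus $\cM$ is this isotypic part, twisted by the unitary rank one system $c^\beta$. So $\cH$ is a polarizable variation.

The top degree parts of (\ref{rel}) do not involve $\beta$, and they come from a regular sequence. So for every $\beta$ in the cell, $\mathrm{gr}\,\cM$ is the same vector bundle, with Hilbert series $(1-y)^{m-r}\sum_ky^{|k|}$. By Lemma \ref{lead}, the sum counts the monomial basis of the $(\C^\times)^m/T$-equivariant cohomology of $\coprod Y_x$. This cohomology is free over a polynomial ring in $m-r$ variables. Hence $\mathrm{rk}\,\cF_h\cM=\dim\sH_{\le h}$.

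By Lemma \ref{lead}, the leading terms with $|k|\le h$ span $\sH_{\le h}$, and those with $k$ positive span $\sJ_{\le h}$. So $\Phi$ is an isomorphism and the limit of $\cF_h\cM$ is $\sH_{\le h}$. Since $\Phi(\cH)\subset\sJ$, we get $\Phi(\cH)=\sJ$ and (\ref{limit}).

Finally, $\cH$ is spanned by $\Phi[\mathfrak M]$. By Lemma \ref{simple} it has no proper nonzero algebraic flat subbundle. For rational $\beta$ its singularities are regular, so the monodromy is irreducible.
\end{proof}

\subsection{Invariant Hermitian form}

For $a,b\in\sJ$ define
\begin{equation}\label{pair}
\langle a,b\rangle=\sum_x\int_{Y_x}a\,\bar b\;\prod_{i\in S_x}D_i\ \prod_{i=1}^m\frac{\pi}{\sin\pi w_i(x+\xi)} ,
\end{equation}
where $x$ runs over the sectors and $a$ is lifted to compact supports. The last two factors together form a unit. By Poincar\'e duality the form is well defined and nondegenerate.

\begin{Lemma}\label{cont}
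{\it Near $z=0$, the function $\langle\Phi_k,\Phi_{k'}\rangle$ is real analytic in $(z,\beta)$ on the open set where $k$ and $k'$ are admissible.}
\end{Lemma}

\begin{proof}
For small general $\delta\in\R^m$, the sectors of $\beta+\delta$ are the torus fixed points of the varieties $Y_x$. By localization, the sum (\ref{pair}) for $\beta+\delta$ is the equivariant version of (\ref{pair}) for $\beta$, with $D_i$ replaced by $D_i+\delta_i$. Each term of $\Phi_k$ has compact support, so each term of the double series is analytic at $\delta=0$. The series converges uniformly for complex $\delta$ in a small product of circles avoiding the poles of the fixed point contributions. By Cauchy's formula it converges uniformly near $\delta=0$.
\end{proof}

\begin{Lemma}\label{flat}
{\it The form (\ref{pair}) is invariant under the monodromy of $\cH$.}
\end{Lemma}

\begin{proof}
We use the Coulomb branch integral of \cite{BC,DGLL}. For positive $k,k'$, choose a real $x$ with $w_i(x)+(k_i+k_i')/2>0$ for all $i$. Put $\sigma^\pm=x+i\zeta\pm d/2$ and
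$$
\cZ_{k,k'}=(-1)^{|k|}\sum_{d\in\Lambda}\int_{\Lambda\otimes\R}\frac{d\zeta}{(2\pi)^r}\;z^{-\sigma^+}\bar z^{-\sigma^-}\prod_i\frac{\Gamma(w_i(\sigma^+)+k_i)}{\Gamma(1-w_i(\sigma^-)-k'_i)} .
$$
For $a-a'\in\Z$, the ratio $\Gamma(a)/\Gamma(1-a')=\pm\Gamma(a')/\Gamma(1-a)$ has a pole only if $a,a'\in\Z_{\le0}$. So the product is regular on the contour. By Stirling's formula it grows polynomially in $(\zeta,d)$.

Its Fourier transform $\cZ_{k,k'}$ is therefore a single-valued distribution on $T^\vee$. It is independent of $x$ and continuous in $\beta$. It satisfies (\ref{rel}) and (\ref{conn}) in $(k,z)$, and their conjugates in $(k',\bar z)$. On $U^{ab}$ these equations reduce to a flat system of finite rank, so $\cZ_{k,k'}$ is real analytic there. It suffices to prove that $\cZ_{k,k'}=\langle\Phi_k,\Phi_{k'}\rangle$ near $z=0$.

By Lemma \ref{cont} we may assume that $\beta$ lies in an open cell. Then $\cH=\cM$, each $Y_x$ is a point, and $\cZ$ is a flat sesquilinear form on $\cM$. Different sectors have different monodromy characters $z^{-x}$, so this form is diagonal.

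To find its entry at a sector $x$, take $k'=k$ with $x_k=x$ and $\nu=0$. Use the $w_i+k_i$, $i\in S_x$, as coordinates, and move each contour from slightly right of $0$ to slightly left of $0$. This is allowed after pairing with a test function. As $s\to0$, the only contribution to $|z^x|^2\cZ_{k,k}$ which does not decay is the full residue at $\sigma^\pm=x$. It equals
$$(-1)^{|k|}\prod_{i\notin S_x}\frac{\Gamma(\{w_i(x)\})}{\Gamma(1-\{w_i(x)\})}.$$
By Lemma \ref{lead} and the reflection formula, $|z^x|^2\langle\Phi_k,\Phi_k\rangle$ has the same limit.
\end{proof}

\subsection{Polarization}

\begin{Proposition}\label{toric}
{\it For every real $\beta$, the form (\ref{pair}) polarizes $(\cH,\cF)$ on a Zariski open subset of $T^\vee$ containing the region near $z=0$.}
\end{Proposition}

\begin{proof}
An irreducible local system has at most one flat Hermitian form up to a real scalar. So for rational $\beta$ the claim follows from Lemmas \ref{filt} and \ref{flat}.

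For real $\beta$, choose positive $\omega_k$ whose monomials $D^\nu$ form a homogeneous basis of $\sJ$. We work on the open set where these sections are independent. Let $\delta_h(z,\beta)$ be the Gram determinant of those with $|k|\le h$. It is real analytic in $z$ and in $\beta$ along the cell.

We first show that $\delta_h(\cdot,\beta)\not\equiv0$. Apply the decomposition theorem to the map from $Y_x$ to its affine cone. The image of $H_c^\bullet\to H^\bullet$ is the sum of the summands supported at the vertex, so $\theta(\xi)$ satisfies hard Lefschetz on it \cite{dCM}. Normalize the sections as in Lemma \ref{lead}, and rescale them by powers of $|\log s|$ according to their degrees. As $s\to0$, the Gram matrix tends to that of $\int a\bar b\,e^{2\theta(\xi)}$ on $\sJ_{\le h}$, up to a nonzero constant in each sector. By the Lefschetz decomposition, nondegeneracy reduces to
$$\det\Big(\frac1{(N-a-b)!}\Big)_{0\le a,b\le l}\neq0,\qquad 0\le l\le N .$$
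This determinant is, up to sign, the inverse hook product of a rectangle.

Now let rational points $\beta'$ of the cell tend to $\beta$. Given $z$, choose a small circle centered at $z$, in a complex line, on which $\delta_h(\cdot,\beta)\not\equiv0$. By (H1), $\log|\delta_h(z,\beta')|$ is at least its average over the circle. By analyticity these averages have a finite limit. Hence $\delta_h(z,\beta)\ne0$. The sign conditions and transversality then pass to the limit.
\end{proof}

\section{Anti-invariant part}\label{anti}

From now on $\beta$ is determined by an admissible $\e$, so $k=0$ is admissible.

\subsection{Action of the Weyl group}

The Weyl group $W$ permutes the $w_i$. It acts on $\cH$, preserving the filtration and the form. Its fixed locus in $T^\vee$ is $\mathsf K$. Let $\cH^-$ be the anti-invariant part of $\cH|_{\mathsf K}$. By Proposition \ref{toric} it is a polarized variation on a Zariski open subset of $\mathsf K$. By (\ref{limit}) its Hodge numbers are the graded dimensions of the anti-invariant part $\sJ^-$.

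Let $\Delta(\sigma)$ be the product of the positive roots, and put $\mathsf c=(-1)^{\deg\Delta}|W|$. By Lemma \ref{simple}, the series
$$\omega^\tau=\Phi[\Delta\,\tau f_0],\qquad \tau\in\C[\sigma]^W,$$
are algebraic sections which span $\cH^-$. They satisfy $\nabla_i\omega^\tau=-\omega^{\lambda_i\tau}$.

\subsection{Vanishing cycles}

\begin{Lemma}\label{bound}
{\it The dimension of $\sJ^-$ in degree $p+\deg\Delta$ is at most the coefficient of $y^p$ on the right side of (\ref{hodge}). In particular, $\dim\sJ^-\le\dim H_\e$.}
\end{Lemma}

\begin{proof}
Consider the smooth variety $\sY=(M\oplus\g)\git_\theta G$ with the function $\sW(v,\varphi)=\langle\mu(v),\varphi\rangle$. At a critical point, $\mu(v)=0$ and $\varphi$ annihilates $(v,\varphi)$. Stabilizers are trivial, so $\varphi=0$. Thus the critical locus is $X$. The Hessian pairs $\varphi$ with $d\mu$, so it is nondegenerate and split on the normal bundle.

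Let $t$ act on $\g$ by $e^{-2\pi i\hbar}$. Then $\sW$ is $t$-invariant. The fixed locus $\sY^t$ is the disjoint union, over sectors modulo $W$, of the varieties
$$\sY_x=\C^{S_x}\git_\theta G_x,$$
where $G_x$ is the centralizer of $e^{2\pi ix}$. The critical locus of $\sW$ on $\sY_x$ is $X_x=X^t\cap\sY_x$. Its codimension is $2e_x$, where $e_x$ is the number of arrows in $S_x$ coming from $\g$.

Dilations contract $\sY_x$ to a compact subvariety, and $\sW$ is homogeneous of positive degree. So $H^\bullet(\sY_x,\sW^{-1}(1))$ is the cohomology of the sheaf of vanishing cycles:
$$H^{2j+2e_x}(\sY_x,\sW^{-1}(1))=H^{2j}(X_x).$$
A class with compact support vanishes on a distant fiber of $\sW$, and all nonzero fibers are isotopic. Hence the image of $H_c^{2j+2e_x}(\sY_x)\to H^{2j+2e_x}(\sY_x)$ has dimension at most $b_{2j}(X_x)$.

Next we compare $Y_x$ with $\sY_x$, as in \cite{Ma}. Let $W_x$ and $\Delta_x$ be the Weyl group and the product of the positive roots of $G_x$. The level set of the real moment map of $G_x$, divided by the compact torus, is a closed submanifold of $Y_x$ dual to $\pm\Delta_x$. It is also a flag bundle over $\sY_x$. Restriction followed by integration over the fibers gives a map $\kappa$ on both $H^\bullet$ and $H_c^\bullet$. For a $W_x$-invariant polynomial $a$ and $b\in H_c^\bullet(Y_x)$ we have
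$$\kappa(\Delta_xa)=\pm|W_x|\,a,\qquad \int_{Y_x}b\,\Delta_xa=\pm\int_{\sY_x}\kappa(b)\,a .$$
By Poincar\'e duality, $\kappa$ is injective on anti-invariants. It sends $\sJ$ into the image of $H_c^\bullet$.

So $b_{2j}(X_x)$ bounds the contribution of the $W$-orbit of $x$ to $\sJ^-$ in degree
$$j+e_x+\deg\Delta_x-\sum_i\lfloor w_i(x)\rfloor .$$
To simplify this, note that
$$\sum_\alpha\lfloor1-\hbar-\alpha(x)\rfloor=e_x-\sum_\alpha\lfloor\hbar+\alpha(x)\rfloor,\qquad \sum_\alpha\lfloor\alpha(x)\rfloor=\deg\Delta_x-\deg\Delta .$$
The weights $w$ of $TX$ are those of $M$, minus the $\alpha$, minus the $\hbar+\alpha$. Their sum is $\frac12\hbar\dim X$. So the degree equals
$$j+\deg\Delta-\sum_w\lfloor w\rfloor=j+\deg\Delta+\iota(X_x).$$
Finally, the Bia\l ynicki-Birula decomposition shows that $X$ and $X^t$ both have the same total Betti number as $X^\bT$.
\end{proof}

\subsection{Vertex functions as Gamma series}

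For the rest of this section $\e$ is generic. Let $E$ be the bundle with Chern roots $\hbar+\alpha(\sigma)$. Then $X\subset M\git G$ is the zero locus of a transverse section of $E$. Put
$$A_+=\Gamma(1+M)\Gamma(1-E),\qquad A_-=\Gamma(1-M)\Gamma(1+E).$$
Since $TX=M-E-\g$ and $\g$ is self-dual, $A_+/A_-=\Gamma(1+TX)/\Gamma(1-TX)$.

The construction of $\kappa$ is $\bT$-equivariant, and the $\bT$-fixed loci of $M\git G$ and $M\git T$ are compact. This gives Martin's formula
\begin{equation}\label{martin}\mathsf c\int_{M\git G}g=\int_{M\git T}\Delta^2g .\end{equation}
We absorb the sign $(-1)^{\sum_{\alpha>0}\alpha(d)}$ into the K\"ahler variables. This multiplies $z^\lambda$ by a constant class $u$ with $u\bar u=1$, so (\ref{form}) does not change.

\begin{Lemma}\label{vertex}
{\it For symmetric polynomials $\tau$ and $g$,
$$\mathsf c\int_Xz^{-\lambda}V^\tau g=\int_{M\git T}\omega^\tau\,\Delta\,g\,A_- .$$}
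\end{Lemma}

Here $\omega^\tau$ is restricted from the $Y_x$ to the components of $(M\git T)^\bT$. These are the nonempty subvarieties on which all coordinates from $\g$ vanish.

\begin{proof}
This is the usual localization computation; compare \cite{We}. The rotation-fixed quasimaps to $M\git G$, nonsingular at $\infty$, are labeled by $d\in\Lambda/W$. They form the quotient of the stable part of $M^{d\ge0}$ by the parabolic subgroup of $d$. Inside it, the fixed quasimaps to $X$ are cut out by $\mu$, and their virtual class pushes forward to the Euler class of $E^{d\ge0}$.

Dividing by the virtual normal bundle and pushing forward to $M\git G$, we find that the image of $V^\tau$ is
$$
\sum_{d\in\Lambda}z^d\,\tau(\sigma-d)\,\frac{e(E)\prod_{i\in M}R_{\rho_i(d)}(w_i)}{\prod_\alpha R_{\alpha(d)}(\alpha)R_{\alpha(d)}(\hbar+\alpha)},\qquad R_l(w)=\frac{\prod_{j\le0}(w-j)}{\prod_{j\le l}(w-j)} .
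$$
Now
$$R_l(w)=(-1)^l\frac{\Gamma(1-w)}{\Gamma(1-w+l)}=\frac{\Gamma(w-l)}{\Gamma(w)},\qquad R_l(w)R_{-l}(-w)=(-1)^l\frac{w}{w-l}.$$
With our sign convention, the term of degree $d$ is therefore $z^d\,(\Delta\tau f_0)(\sigma-d)\,A_-/\Delta(\sigma)$. It remains to apply (\ref{martin}).
\end{proof}

\subsection{Comparison of the Hermitian forms}

\begin{Proposition}\label{compare}
{\it For generic $\e$ we have $\langle\omega^\tau,\omega^{\tau'}\rangle=\mathsf c\,(\hat\tau,\hat\tau')_z$ near $z=0$.}
\end{Proposition}

\begin{proof}
On a component of $(M\git T)^\bT$, the equivariant Chern roots are $x+\xi$ for a distinguished representative $x$ of a sector. For a symmetric polynomial $g$, let $[g]\in\sH$ have component $(\Delta\,g\,e(E))(x+\xi)$ in these sectors and zero in the others. The factor $e(E)$ is a unit times the class of the compact fixed component. So $[g]\in\sJ^-$.

At such an $x$, a weight of $M$ or $E$ is an integer only if it is zero. Using $\Gamma(1+w)\Gamma(1-w)=\pi w/\sin\pi w$, we see that (\ref{pair}) becomes the localization formula for
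$$\langle a,[g]\rangle=\int_{M\git T}a\,\Delta\,\bar g\,A_+A_- .$$
By (\ref{martin}) and Lemma \ref{vertex},
$$\langle[g'],[g]\rangle=\mathsf c\int_Xg'\bar g\,A_+A_-,\qquad \langle\omega^\tau,[g]\rangle=\mathsf c\int_Xz^{-\lambda}V^\tau\,\bar g\,A_+ .$$
The first pairing has rank $\dim H_\e$, because tautological classes span $H_\e$. By Lemma \ref{bound}, the classes $[g]$ therefore exhaust $\sJ^-$. The second formula then shows that $\omega^\tau=[g']$ with $g'|_X=z^{-\lambda}V^\tau/A_-$. Substituting this into the first formula gives
$$\langle\omega^\tau,\omega^{\tau'}\rangle=\mathsf c\int_X z^{-\lambda}V^\tau\ \overline{z^{-\lambda}V^{\tau'}}\ \frac{A_+}{A_-}.$$
Since $\hat\tau=\Psi z^\lambda\cdot z^{-\lambda}V^\tau$, this is the claim.
\end{proof}

\section{Proofs of the main theorems}

\subsection{The polarized variation}

Choose $\tau_1,\dots,\tau_N$ lifting a homogeneous basis of $H^\bullet(X)$. Then the $\hat\tau_a$ form a frame near $z=0$ for all $\e$. The $\omega^\tau$ are derivatives of $\Phi_0$. So by Lemma \ref{cont}, the Gamma form extends continuously to all admissible $\e$, and Proposition \ref{compare} remains true there.

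The form on $\cH^-$ is nondegenerate and the $\omega^\tau$ span $\cH^-$. Hence every linear relation among the $\hat\tau$ with rational coefficients also holds among the $\omega^\tau$. We obtain a surjection
$$H_\e\longrightarrow\cH^-,\qquad\hat\tau\mapsto\omega^\tau .$$
It is rational in $z$, and it is flat by (\ref{div}). The Gamma form is the pullback of $\mathsf c^{-1}\langle\ ,\ \rangle$. So it is monodromy invariant, and its radical is the kernel of this map.

Set $\cF_p=\cF_{p+\deg\Delta}\cH^-$. This is a polarized variation on a Zariski open subset of $U$, and it extends to $U$ by (H2). This proves parts (a) and (b) of Theorem \ref{main}.

\subsection{Determinant of the Gamma form}

Assume that $X^t$ is compact at the parameter $\e_0$. If the Gamma form is nondegenerate, then $\dim\sJ^-=\dim H_\e$, and all inequalities of Lemma \ref{bound} are equalities. So nondegeneracy implies (c).

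The determinant of $\Psi z^\lambda$ is obtained by integrating $\mathrm{tr}\,\mathbf m_i(z)$. It is therefore finite and nonzero for all $\e$. It remains to study the Gram determinant of (\ref{form}) in a basis of $H^\bullet_\bT(X)$.

Fix a general cocharacter close to the dilation, and let $\mathrm{sgn}\,w$ be the sign of a weight $w$ on it. For a component $F$ of $X^\bT$, let $b_F$ be its total Betti number. By the Bia\l ynicki-Birula decomposition, restriction to $X^\bT$ has determinant $\prod_F\prod_{\mathrm{sgn}\,w<0}w^{b_F}$. So, up to a nonzero constant, the Gram determinant is
$$\prod_F\prod_{w}\Big(w^{-\mathrm{sgn}\,w}\,\frac{\Gamma(1+w)}{\Gamma(1-w)}\Big)^{b_F},$$
where $w$ runs over the normal weights of $F$.

Only the factors with $w(\e_0)\in\Z$ have a zero or a pole at $\e_0$. Collect those proportional to a given character $\chi$. Each has order $\pm\mathrm{sgn}\,w$ along the hyperplane $\chi=\chi(\e_0)$, with a sign depending only on $\chi$.

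These $w$ are exactly the normal weights of $F$ in the fixed locus of $(\ker\chi)^\circ$ on $X^t$. This locus is compact, so its Poincar\'e polynomial can be computed from either the attracting or the repelling cells. Comparing the derivatives at $1$ gives
$$\sum_Fb_F\sum_w\mathrm{sgn}\,w=0 .$$
Thus the zeros and poles cancel, and Theorem \ref{main} is proved. \qed

\subsection{Filtration by degree}

Let $\e$ be as in Theorem \ref{HR}. Positivity on the cycles of $M$ means that the flow of $\e$ contracts $X$ to a compact set. The only integral tangent weight is $0$, and every component of $X^t$ meets $X^\bT$. So $X^t$ is the fixed locus of this flow, and it is compact.

Since $|w|<1$, the number $\iota(F)=-\sum\lfloor w\rfloor$ counts the negative weights. By the Bia\l ynicki-Birula decomposition, (\ref{hodge}) gives $h_p=b_{2p}(X)$.

The vector $k=0$ is positive. By (\ref{conn}), $\omega^\tau$ lies in $\cF_{\deg\tau+\deg\Delta}\cH$. Hence $H_\e^{\le p}\subset\cF_p$. The ranks agree, so the two filtrations coincide.

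It remains to fix the sign. The function $(1,1)_z$ is continuous and nonzero, so we may take $\e$ generic. As $s\to0$, it is dominated by the component $F$ whose normal weights are all positive. The leading term is a positive multiple of $\prod_w\Gamma(w)/\Gamma(1-w)$ times the volume of $F$. So $(1,1)_z>0$, and Theorem \ref{HR} is proved. \qed

\section{The Hilbert scheme}

\subsection{Hodge structure on the Fock space}

Let $X=\Hilb$ with $n\ge2$, so that $\hbar=\e_1+\e_2$. The space $H_\e$ has the Nakajima basis $p_\mu$, labeled by partitions $\mu$ of $n$. The class $p_\mu$ has complex degree $n-\ell(\mu)$. The qde of \cite{OP}, with $q=-z$, is $z\partial_z\psi=\mathbf m(z)\psi$, where
\begin{multline*}
\mathbf m(z)=\frac12\sum_{k,l>0}\big(\e_1\e_2\,\alpha_{k+l}\alpha_{-k}\alpha_{-l}-\alpha_{-k-l}\alpha_k\alpha_l\big)\\
+\frac\hbar2\sum_{k>0}k\,\frac{z^k+1}{z^k-1}\,\alpha_{-k}\alpha_k-\frac{n\hbar}2\,\frac{z+1}{z-1}.
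\end{multline*}
By Remark \ref{gw}, our theorems apply to this equation.

\begin{Theorem}\label{hilb}
{\it Let $\e_1,\e_2>0$ and $\e_1+\e_2<1$. Assume that $d\e_1,d\e_2\notin\Z$ for $1\le d\le n$.
\begin{itemize}
\item[(a)] The qde underlies a variation of Hodge structure polarized by the Gamma form. The polynomial $\sum h_py^p$ is the coefficient of $Q^n$ in
$$\prod_{d\ge1}\frac1{1-Q^d\,y^{\,d-1-\lfloor d\e_1\rfloor-\lfloor d\e_2\rfloor}} .$$
\item[(b)] The subspaces $\mathrm{span}\{p_\mu:\ell(\mu)\ge n-p\}$ form the Hodge filtration of a polarized variation if and only if $\e_1,\e_2<1/n$.
\end{itemize}}
\end{Theorem}

\begin{proof}
The weights of $M$ may be taken to be $\e_1,\e_2,\hbar/2,\hbar/2$, so $\e$ is positive. The element $t$ has no orbit of size at most $n$ in $\C^2\setminus0$, so $X^t$ is compact. Thus Theorem \ref{main} applies.

By the Bia\l ynicki-Birula decomposition of $X^t$, the right side of (\ref{hodge}) does not change under a small perturbation of $\e$. For generic $\e$ it equals $\sum_\lambda y^{-\sum\lfloor w\rfloor}$, where $w$ runs over the tangent weights at the fixed point $\lambda$.

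Let $\vartheta$ be the odd theta function of modulus $q$, and put $\mathrm{Ell}_n=\sum_\lambda\prod_w\vartheta(yt^w)/\vartheta(t^w)$. Waelder's equivariant DMVV formula \cite{W} reads
$$\sum_nQ^n\,\mathrm{Ell}_n=\exp\sum_{a,d\ge1}\frac{Q^{ad}}{ad}\sum_{b=0}^{d-1}\mathrm{Ell}_1\big(e^{2\pi ib/d}q^{a/d};\,y^a,t_1^a,t_2^a\big).$$
Substitute $t_i=q^{\e_i}$ and let $q\to0$. Since $\vartheta(yq^w)/\vartheta(q^w)\to y^{-\lfloor w\rfloor-1/2}$, replacing $Q$ by $Qy$ gives (a).

The tangent weights are $(a+1)\e_1-l\e_2$ and $(l+1)\e_2-a\e_1$, where $a$ and $l$ are arm and leg lengths. If $\e_1,\e_2<1/n$, they lie in $(-1,1)$, and Theorem \ref{HR} applies.

Otherwise all Hodge degrees in (a) lie between $0$ and $n-2$. For the filtration by length, the graded part of $\mathbf m(z)$ is a multiple of the joining operator $\sum\alpha_{-k-l}\alpha_k\alpha_l$. Its $(n-1)$-st power is nonzero. So an irreducible summand would have $n$ different Hodge degrees, contradicting (H3).
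\end{proof}

\subsection{Walls and unitarity}

The exponent $d-1-\lfloor d\e_1\rfloor-\lfloor d\e_2\rfloor$ is the number of points of $\frac1d\Z$ between $\e_1$ and $1-\e_2$. So the Hodge numbers change only when an endpoint of this interval crosses one of the walls of \cite{S1}. The Gamma form is definite exactly when the interval contains no wall.

\begin{Remark}
The restriction to the triangle loses little. Any real pair with $\hbar,d\e_1,d\e_2\notin\Z$ for $1\le d\le n$ can be moved into it by an integral shift and a change of sign. By \cite[Theorem 2 and Proposition 1]{OP}, the shift preserves the monodromy and the change of sign dualizes it.
\end{Remark}

\begin{Remark}
For $0<\e_1,\e_2<1/n$, the Higgs bundle of the variation is the trivial bundle $H^\bullet(X)$. Its Higgs field is $-dz/z$ times the ordinary, non-equivariant cup product with the divisor. The Gamma form therefore gives an explicit solution of Hitchin's equations for this classical Higgs field. The associated flat connection is the quantum one.
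\end{Remark}

\appendix

\section{The case $n=2$}

The coordinates of the section $1$ in a flat frame solve
$$\Big((z\partial_z)^2+\hbar\,\frac{z-1}{z+1}\,z\partial_z+\e_1\e_2\Big)f=0 .$$
The exponents are $\e_1,\e_2$ at $z=0$ and $z=\infty$, and $0,1-2\hbar$ at $z=-1$. The Schwarz triangle has angles
$$\pi|\e_1-\e_2|,\qquad\pi|\e_1-\e_2|,\qquad\pi|1-2\hbar| .$$
Their sum is less than $\pi$ exactly when $0<\e_1,\e_2<1/2$. This is the range given by Theorem \ref{hilb}.

\section{The case $n=3$}

For $\e_1\ge\e_2$ in the triangle, Theorem \ref{hilb} gives:
$$
\begin{array}{c|c}
\text{region}&(h_0,h_1,h_2)\\ \hline
\e_1<1/3&(1,1,1)\\
1/3<\e_1<1/2,\ \ \e_2<1/3&(1,2,0)\\
1/3<\e_2\le\e_1<1/2&(2,1,0)\\
1/2<\e_1<2/3,\ \ \e_2<1/3&(2,1,0)\\
\text{remaining chambers}&(3,0,0)
\end{array}
$$
In the first row the Hodge flag is $\langle p_1^3\rangle\subset\langle p_1^3,p_1p_2\rangle$. In the last row the monodromy is unitary.

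\end{document}
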